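\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{q}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\D}{\slashed D}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline\partial}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}

\title{Every $\Z_2$-Harmonic Spinor Branched Along a Link is a Limit of Two-Spinor Seiberg-Witten Monopoles}
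\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Phi_0$ be a $\Z_2$-harmonic spinor on a closed 3-manifold $Y$, branched along a smooth link. This article shows that $\Phi_0$ is a renormalized limit of two-spinor Seiberg-Witten monopoles on $Y$, where the metric is fixed and the auxiliary connections converge smoothly. No non-degeneracy, isolatedness, unobstructedness or transversality is assumed. When $\Phi_0$ is non-degenerate, the auxiliary connection need only be changed inside an arbitrary small ball, so one obtains concentrating solutions of the unperturbed equations on the whole complement of that ball. The main ingredients are an estimate for the linearized equations that is uniform in the concentration parameter, and a density theorem for non-degenerate $\Z_2$-harmonic spinors.
\end{abstract}

\tableofcontents

\section{Introduction}

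Moduli spaces of generalized Seiberg-Witten equations are often non-compact. Building on Taubes's work on $\mathrm{PSL}(2,\C)$ connections \cite{T1}, Haydys and Walpuski \cite{HW} proved that a divergent sequence of two-spinor monopoles on a closed 3-manifold subconverges, after renormalization, to a \emph{$\Z_2$-harmonic spinor}. The background data may vary along the sequence as long as they converge (see \cite[\S2.1]{P1}). Parker \cite[Question 1.1]{P1} asked how far this statement can be reversed.

\begin{q}\label{question}
\emph{Given a $\Z_2$-harmonic spinor, is there a sequence of monopoles degenerating to it?}
\end{q}

Doan and Walpuski \cite{DW1} treated the case of an empty singular set. Suppose instead that the singular set $\cZ_0$ is a non-empty smooth link. Assuming the spinor is non-degenerate and isolated, Parker \cite{P1} solved the extended equations on a tube about $\cZ_0$ of radius $\frac12\e^{1/2}$, where $\e\to0$ is the concentration parameter. In \cite{P3} he combined these local solutions with the deformation theory of \cite{P2} to obtain monopoles on the closed manifold. That theorem assumes in addition that the spinor is unobstructed and that the background moves along a path with transverse spectral crossing. The deformation theory of \cite{P2,HPW} is restricted to non-degenerate spinors.

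We show that when $\cZ_0$ is a smooth link, the answer to Question \ref{question} is always yes.

\subsection{Main Results}

Let $(Y,g_0)$ be a closed, connected, oriented Riemannian 3-manifold with spin bundle $S_0$, and let $E\to Y$ be an $SU(2)$-bundle. The metric is never varied. The bundle $S_0\otimes_\C E$ is the complexification of a real Clifford module $W$ of rank 4. Fix a Hermitian line bundle $L$ and an $SU(2)$-connection $B$ on $E$. A {\bf monopole} for $B$ in the $\mathrm{Spin}^c$ structure $S_0\otimes L$ is a section $\Psi$ of $W\otimes_\R L$ together with a unitary connection $A$ on $L$ such that
\begin{equation}\label{SW}
\D_{A,B}\Psi=0,\qquad \star F_A+\tfrac12\mu(\Psi,\Psi)=0 .
\end{equation}

\begin{defn}
A {\bf $\Z_2$-harmonic spinor} $(\cZ_0,A_0,\Phi_0)$ for $B_0$ consists of a smooth link $\cZ_0\subset Y$, the flat connection $A_0$ of a Euclidean line bundle $\ell\to Y-\cZ_0$, and a section $\Phi_0$ of $W\otimes\ell$ with
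\[
\D_{A_0,B_0}\Phi_0=0,\qquad \|\Phi_0\|_{L^2}=1,\qquad \nabla\Phi_0\in L^2 .
\]
It is {\bf non-degenerate} if $|\Phi_0|\geq c\,\mathrm{dist}(\cdot,\cZ_0)^{1/2}$ on $Y$ for some $c>0$. The link may be empty, in which case non-degenerate means nowhere zero.
\end{defn}

A degenerate spinor may vanish to higher order along any closed subset of $\cZ_0$, and it may have further zeros accumulating on $\cZ_0$.

Orient the components $\cZ_i$ of $\cZ_0$, and let $m_i\geq0$ be the largest integer with $|\Phi_0|=O(\mathrm{dist}(\cdot,\cZ_i)^{m_i/2})$. This integer is finite, and it is odd exactly when $A_0$ has holonomy $-1$ around $\cZ_i$ (Proposition \ref{expansion}). For integers $\mathbf d=(d_i)$ with $d_i\equiv m_i \pmod 2$, Section \ref{spinc} defines an extension $L_{\mathbf d}\to Y$ of $\ell\otimes\C$ with
\[
c_1(L_{\mathbf d}^2)=-\sum_i d_i\,\mathrm{PD}[\cZ_i].
\]

The first result replaces the shrinking tube in \cite[Theorem 1.2]{P1} by the complement of an arbitrary open set.

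\begin{thm}\label{maina}
Let $(\cZ_0,A_0,\Phi_0)$ be a non-degenerate $\Z_2$-harmonic spinor for $B_0$, with any orientation of $\cZ_0$. Let $U\subset Y-\cZ_0$ be non-empty and open, and let $\kappa>0$. There is a finite-dimensional space $V\subset\Omega^1_c(U;\su(E))$ and, for every small $\e>0$, a smooth monopole $(\Psi_\e,A_\e)$ on $Y$ in $S_0\otimes L_{(1,\dots,1)}$ for a connection $B_\e\in B_0+V$. In particular, $(\Psi_\e,A_\e)$ solves \eqref{SW} for $B_0$ on $Y-U$. Moreover:
\begin{enumerate}
\item[(i)] $B_\e-B_0=O(\e^{4/3-\kappa})$ and $\|\Psi_\e\|_{L^2}=\e^{-1}+O(\e^{1/3-\kappa})$.
\item[(ii)] For every compact $K\subset Y-\cZ_0$ and every $k$,
\[
\|\e\Psi_\e-\Phi_0\|_{C^k(K)}+\|A_\e-A_0\|_{C^k(K)}\leq C_{K,k}\,\e^{4/3-\kappa}.
\]
\item[(iii)] $|\e\Psi_\e|\to|\Phi_0|$ in $C^{0,1/5}(Y)$, and $\|F_{A_\e}\|_{L^2}\asymp\e^{-2/3}$ if $\cZ_0\neq\emptyset$.
\end{enumerate}
\end{thm}

The second result drops non-degeneracy as well.

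\begin{thm}\label{mainb}
Let $(\cZ_0,A_0,\Phi_0)$ be any $\Z_2$-harmonic spinor for $B_0$, and let $d_i$ be any integers with
\[
|d_i|\leq m_i,\qquad d_i\equiv m_i\pmod 2 .
\]
There are connections $B_n\to B_0$ in $C^\infty(Y)$ and smooth monopoles $(\Psi_n,A_n)$ for $B_n$ in $S_0\otimes L_{\mathbf d}$ such that $\|\Psi_n\|_{L^2}\to\infty$ and, with $\Phi_n=\Psi_n/\|\Psi_n\|_{L^2}$,
\[
(\Phi_n,A_n)\to(\Phi_0,A_0)\ \text{ in }C^\infty_{loc}(Y-\cZ_0),\qquad |\Phi_n|\to|\Phi_0|\ \text{ in }C^{0,1/5}(Y).
\]
\end{thm}

Theorem \ref{mainb} follows from Theorem \ref{maina} and the fact that non-degenerate spinors are dense (Theorem \ref{density}).

The third result concerns the gauge-fixed linearization $\cL_\e$ at the de-singularized configurations of Section \ref{desing}. Write $\|\cdot\|$ for the $L^2$ norm, and set $R=(r^2+\e^{4/3})^{1/2}$, where $r$ is comparable to the distance to $\cZ_0$.

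\begin{thm}\label{mainc}
In the setting of Theorem \ref{maina}, let $0<\nu<\frac12$. For small $\e$,
\[
\|R^{-\nu}\xi\|+\|R^{1-\nu}\nabla\xi\|\leq C_\nu\big(\|\cL_\e\xi\|+\|\xi\|\big)\qquad\text{for all }\xi\in H^1(Y),
\]
with $C_\nu$ independent of $\e$. For a suitable finite-dimensional $V\subset\Omega^1_c(U;\su(E))$, the operator $(\xi,b)\mapsto\cL_\e\xi+\gamma(b)\Phi_0$ has a right inverse $L^2\to L^2\oplus V$ that is bounded independently of $\e$.
\end{thm}

\begin{rem}
The local solutions of \cite{P1} carry an auxiliary 0-form, whereas ours solve \eqref{SW} itself. The estimate for the inverse in \cite{P1} loses a power of $\e$. It is stated in different norms, so there is no conflict with Theorem \ref{mainc}. The theorem of \cite{P3} gives information that ours do not: under its hypotheses the monopoles lie over a prescribed path of backgrounds, whereas here the construction selects $B_\e$.
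\end{rem}

\begin{rem}
The compactness theorem also permits branching sets that are not submanifolds (see \cite{TW} for local models and \cite{LPZ} for recent regularity results). We do not settle Question \ref{question} for those. We also do not prove that $|d_i|\leq m_i$ is necessary. For multiplicities of blow-up sets in general, see Haydys \cite{Hay}.
\end{rem}

\subsection{Motivation for Approach}

\noindent\emph{1.2.1. A uniform estimate.} The limiting Dirac operator has infinite-dimensional cokernel on $H^1$, and \cite{P3} cancels this cokernel by moving $\cZ_0$. We keep $\cZ_0$ fixed and work in the graph norm of $\cL_\e$. Rescale both the normal and the tangential coordinates by the size of the leading coefficient of $\Phi_0$. The model operator then becomes translation invariant along $\cZ_0$, and its tangential and normal parts anticommute exactly. A weighted estimate on the normal planes prevents sections of bounded graph norm from concentrating along $\cZ_0$, so only finitely many obstructions survive. After one correction of the approximate solution, the contraction mapping principle applies.

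\medskip
\noindent\emph{1.2.2. Degenerate spinors.} Wherever $\Phi\neq0$, an error in the Dirac equation can be absorbed into $B$ by dividing by $\Phi$. He and Salm \cite{HS} use a division of this kind, together with formal solutions along $\cZ_0$, to make certain $\Z_2$-harmonic 1-forms non-degenerate by changing the metric. They assume a constant vanishing order along each component, which gives a polynomial lower bound on the form. In general there is no such bound. We show that the set where it fails is thin, and we solve the Dirac equation exactly on that set.

\medskip
\noindent\emph{1.2.3. What is borrowed.} The planar fiducial solution is due to Mazzeo, Swoboda, Weiss and Witt \cite{MSWW}. From \cite{P1} we take the idea of inserting it in each normal plane, the Weitzenb\"ock formula, and the use of complex gauge transformations to study the normal operator.

\subsection{Outline}

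Sections \ref{prelim} and \ref{singular} contain the algebra and the local theory of the singular Dirac operator. Section \ref{desing} defines the approximate solutions, and Section \ref{normal} studies the normal operator. Theorems \ref{mainc}, \ref{maina} and \ref{mainb} are proved in Sections \ref{linear}, \ref{ift} and \ref{degenerate} respectively.

Throughout, $\chi$ is a smooth cut-off equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. We use standard elliptic theory freely, including the fact that a harmonic spinor on a connected manifold that vanishes on a non-empty open set is zero.

\section{The Equations and Their Linearization}\label{prelim}

\subsection{Linear Algebra}

Inner products are real. We identify $i\R$ with $\R$, so that $\nabla_{A+a}=\nabla_A+ia$ and $F_{A+a}=F_A+da$. In an oriented orthonormal coframe $e^k$, with $\gamma_k=\gamma(e^k)$,
\[
\mu(\ph,\Psi)=\sum_k\langle i\gamma_k\Psi,\ph\rangle e^k .
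\]
Locally a section of $S_0\otimes E$ is a pair $(\alpha,\beta)$ of $\C^2$-valued functions, and
\[
\gamma_1=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad
\gamma_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\gamma_3=\begin{pmatrix}0&i\\i&0\end{pmatrix}.
\]
The subbundle $W$ consists of the pairs $(\alpha,J\alpha)$, where $J(\alpha_1,\alpha_2)=(-\overline\alpha_2,\overline\alpha_1)$. We identify $W$ with $\C^2$ by means of $\alpha$. The $\gamma_k$ preserve $W$, so $\mu(\Phi,\Phi)=0$ for $\Phi\in W$.

Replacing $B$ by $B+b$ adds the term $\gamma(b)$ to the Dirac operator. The next fact is familiar from transversality arguments, as in \cite{DW2}.

\begin{lm}\label{division}
If $0\neq\Phi\in W$, then $b\mapsto\gamma(b)\Phi$ maps $T^*Y\otimes\su(E)$ onto $W$.
\end{lm}
\begin{proof}
Identify $W$ with $\mathbb H$ so that $T^*Y$ and $\su(E)$ act by left and right multiplication by $\im\,\mathbb H$. Then $\Phi\cdot\im\,\mathbb H=\im\,\mathbb H\cdot\Phi$, and products of two imaginary quaternions span $\mathbb H$.
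\end{proof}

Let $\mathbf b(\Phi,f)$ be the solution of $\gamma(b)\Phi=-f$ of least norm. It is smooth for $\Phi\neq0$, linear in $f$, and satisfies $\mathbf b(c\Phi,cf)=\mathbf b(\Phi,f)$ for real $c\neq0$. It therefore makes sense for sections of $W\otimes\ell$, and
\begin{equation}\label{absorb}
\text{where $\Phi\neq0$, the section $\Phi$ is harmonic for the connection }B+\mathbf b(\Phi,\D_B\Phi).
\end{equation}

\subsection{The Weitzenb\"ock Formula}

Let $(\Psi,A)$ be a configuration, and let $\xi=(\ph,a)$ with $a=(a_0,a')\in\Omega^0\oplus\Omega^1$. Put $\gamma(a)=a_0+\gamma(a')$ and $T_\Psi a=i\gamma(a)\Psi$, so that $|T_\Psi a|=|\Psi||a|$. Define $\cL=\mathcal D_A+M_\Psi$, where
\[
\mathcal D_A\xi=(\D_A\ph,\,-d^*a',\,-da_0+\star da'),\qquad M_\Psi\xi=(T_\Psi a,\,T_\Psi^*\ph).
\]
This operator is formally self-adjoint. Set $\cE=(\D_A\Psi,0,\star F_A+\frac12\mu(\Psi,\Psi))$, and let $Q$ be the symmetric bilinear map with $Q(\xi,\xi)=(i\gamma(a)\ph,0,\frac12\mu(\ph,\ph))$. Writing $(\Psi',A')=(\Psi+\ph,A+a')$, we have
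\begin{equation}\label{extended}
\cE+\cL\xi+Q(\xi,\xi)=\Big(\D_{A'}\Psi'+ia_0\Psi',\ -d^*a'+\langle i\Psi,\ph\rangle,\ \star F_{A'}-da_0+\tfrac12\mu(\Psi',\Psi')\Big).
\end{equation}
Suppose that \eqref{extended} vanishes on $Y$ and $\Psi'\not\equiv0$. Apply $d^*$ to the last component and use $d^*\mu(\Psi',\Psi')=-2\langle i\D_{A'}\Psi',\Psi'\rangle$. This gives $d^*da_0+|\Psi'|^2a_0=0$. Hence $a_0=0$, and $(\Psi',A')$ is a monopole.

The operator $\mathcal D_A=\sum\mathbf c_k\nabla_k$ is a Dirac operator. On forms its symbol is $\mathbf c(e)a=(e\cdot a',-a_0e+e\times a')$. Since $\gamma_2\gamma_3=-\gamma_1$, one has $\gamma(e)\gamma(a)=-\gamma(\mathbf c(e)a)$. Therefore
\begin{equation}\label{weitz}
\mathbf c_kM_\Psi=-M_\Psi\mathbf c_k,\qquad \cL^2=\mathcal D_A^2+M_\Psi^2+\sum_k\mathbf c_kM_{\nabla_k\Psi}.
\end{equation}
Given a positive weight function $R$, define the pointwise quantity
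\[
[\xi]=\big(|\nabla_A\xi|^2+|M_\Psi\xi|^2+R^{-2}|\xi|^2\big)^{1/2}.
\]

\begin{lm}\label{weighted}
Suppose that $|dR|\leq C_0$, that the curvatures of the metric, $B$ and $A$ are bounded by $C_0R^{-2}$, and that $|\nabla_A\Psi|\leq C_0R^{-1}|\Psi|$. Then for $s\in\R$ and compactly supported $\xi\in H^1$,
\[
\|R^s[\xi]\|\leq C(s,C_0)\big(\|R^s\cL\xi\|+\|R^{s-1}\xi\|\big).
\]
\end{lm}
\begin{proof}
By \eqref{weitz} and the Lichnerowicz formula,
\[
\|\nabla_A\xi\|^2+\|M_\Psi\xi\|^2\leq\|\cL\xi\|^2+C\int R^{-2}|\xi|^2+R^{-1}|\Psi||a||\ph| .
\]
Since $|\Psi||a|\leq|M_\Psi\xi|$, Young's inequality gives the case $s=0$. For general $s$, apply this case to $R^s\xi$.
\end{proof}

Where $L=\ell\otimes\C$, decompose $\ph=\ph^\re+\ph^\im$ according to $(W\otimes\ell)\oplus i(W\otimes\ell)$, and put $\xi^\im=(\ph^\im,a)$. This splitting is parallel for $A_0$. If $0\ne\Phi\in W\otimes\ell$, then $T_\Phi$ is $|\Phi|$ times an isometry onto $i(W\otimes\ell)$. Consequently
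\begin{equation}\label{mass}
|M_\Phi\xi|=|\Phi||\xi^\im|,\qquad (M_\Phi\xi)^\re=0\qquad\text{for }\Phi\in W\otimes\ell.
\end{equation}

\section{The Singular Dirac Operator}\label{singular}

Write $\D=\D_{A_0,B_0}$. Expansions like those below are known \cite{Maz,P2,BW}. We include proofs because Section \ref{degenerate} reuses the individual steps.

\subsection{Local Forms}

Near a component of $\cZ_0$, take geodesic normal coordinates $(t,z)$ with $z=x+iy=re^{i\theta}$. Extend $r$ to a smooth function $Y-\cZ_0\to(0,1]$. Let $e_1,e_2,e_3$ be the Gram-Schmidt frame of $\del_t,\del_x,\del_y$. The metric has $g_{tx},g_{ty}=O(r)$, and its normal block is $1+O(r^2)$. Thus $e_1$ is a multiple of $\del_t$, and modulo $\del_t$ the fields $e_2,e_3$ equal $\del_x,\del_y$ up to $O(r^2)$.

Sections of $W\otimes\ell$ become $\C^2$-valued functions that are periodic or antiperiodic in each of $t$ and $\theta$. Coefficient functions of $t$ are always understood to have the appropriate periodicity. Let $\Gamma=\Z$ if the holonomy of the meridian is trivial, and $\Gamma=\frac12+\Z$ otherwise. We have
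\begin{equation}\label{localD}
\D=\D_\perp+P,\qquad \D_\perp=\gamma_2\del_x+\gamma_3\del_y=-2J\delbar,\qquad P=p_0\del_t+p_1\del_x+p_2\del_y+p_3,
\end{equation}
with smooth coefficients, $p_0=\gamma_1+O(r)$ and $p_1,p_2=O(r^2)$.

Let $\cA^s$ be the space of sections on the tube with $|\del_t^a\del_{x,y}^bu|\leq C_{ab}r^{s-b}$ for all $a,b$. Elements of $\cA^\infty=\bigcap_s\cA^s$ are called {\bf flat}. Note that $P\cA^s\subset\cA^s$.

\begin{lm}\label{local}
Let $s\notin\frac12\Z$.
\begin{enumerate}
\item[(a)] If $u$ and $\D u$ lie in $\cA^s$, then $u\in v(t)z^n+\cA^{s+1}$ for a smooth $v$, where $n$ is the element of $\Gamma\cap(s,s+1)$.
\item[(b)] For $f\in\cA^s$ there is $u\in\cA^{s+1}$, supported in a smaller tube, such that $\D u-f$ is flat. This requires only $p_0,p_3\in\cA^0$ and $p_1,p_2\in\cA^1$. If $f$ and the $p_i$ range over bounded subsets of these spaces, then $u$ and $\D u-f$ can be taken in bounded subsets of $\cA^{s+1}$ and $\cA^\infty$.
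\item[(c)] For $n\in\Gamma$ and smooth $v(t)$ there is $\widehat\Phi[v,n]\in vz^n+\cA^{n+3/4}$ with $\D\widehat\Phi[v,n]$ flat. It has an asymptotic expansion in terms
\begin{equation}\label{terms}
c(t)\,r^k(\log r)^pe^{il\theta},\qquad k,l\in\Gamma,\quad k\geq n,
\end{equation}
with finitely many terms for each $k$. If $n=\frac12$, then $\widehat\Phi[v,n]\in vz^{1/2}+\cA^{3/2}$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $\mathcal C$ be convolution with $1/\pi z$ in each normal plane. For $-2<a<-1$, it takes functions that are $O(r^a)$ to functions that are $O(r^{a+1})$. Given $f\in\cA^s$, cut it off and pick $n'\in\Gamma\cap(s+1,s+2)$. Then $z^{n'}\mathcal C(z^{-n'}f)$ is a $\delbar$-primitive of $f$ of size $O(r^{s+1})$. The construction commutes with $\del_t$, and normal derivatives are controlled by interior estimates on discs of radius $r/2$. After another cut-off we obtain a continuous map $K:\cA^s\to\cA^{s+1}$ with $\D_\perp Kf=f$ near $r=0$.

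For (a), the section $u-K\D_\perp u\in\cA^s$ is holomorphic in $z$ near $r=0$, and its Laurent series gives the claim.

For (b), put $f_0=f$ and $f_{k+1}=f_k-\D Kf_k\in\cA^{s+k+1}$. Take $u=\sum_k\chi(r/r_k)Kf_k$, with $r_k$ so small that the first $k$ seminorms in $\cA^{s+k}$ of the $k$th term are at most $2^{-k}$. One sequence $r_k$ serves for a whole bounded family.

For (c), run the same iteration starting from $vz^n$. This time, expand the coefficients of $P$ in Taylor series and find primitives from
\[
2\delbar\big(r^{k+1}(\log r)^pe^{il\theta}\big)=r^ke^{i(l+1)\theta}\big((k+1-l)(\log r)^p+p(\log r)^{p-1}\big).
\]
If $n=\frac12$, then $P(vz^{1/2})\in v_1(t)z^{1/2}+v_2(t)\overline z^{1/2}+\cA^{3/2}$. The primitives $\overline zz^{1/2}$ and $\frac23\overline z^{3/2}$ contain no logarithm, which gives the last assertion.
\end{proof}

We use one result of Taubes \cite[\S1a and \S3]{T2}. Let $\Phi\not\equiv0$ be a harmonic spinor twisted by a Euclidean line bundle defined off its zero set, with $\nabla\Phi\in L^2$ and $|\Phi|$ H\"older continuous on $Y$. Then the frequency function of $\Phi$ at any zero is bounded as the radius tends to 0. In particular, $\Phi$ does not vanish to infinite order at any point.

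\begin{prop}\label{expansion}
Near each component of $\cZ_0$, a $\Z_2$-harmonic spinor $\Phi_0$ has an asymptotic expansion in terms \eqref{terms} with $k\geq0$. For every $t_0$, some coefficient $c(t_0)$ is non-zero. There are $m\geq0$ with $m/2\in\Gamma$ and a smooth $v\not\equiv0$ such that
\[
\Phi_0\in v(t)z^{m/2}+\cA^{m/2+3/4}.
\]
If $m=1$, the remainder lies in $\cA^{3/2}$.
\end{prop}
\begin{proof}
We first show that $\Phi_0\in\cA^0$. If $\Gamma=\Z$, then $\Phi_0$ extends as an $H^1$ solution across the component and is smooth. Otherwise antiperiodicity in $\theta$ gives $\|u/r\|\leq C\|u\|_{H^1}$. Sections vanishing near the component are therefore dense in $H^1$, and the Lichnerowicz formula gives $\|u\|_{H^1}\leq C(\|\D u\|+\|u\|)$ for $u\in H^1$ supported in the tube.

The flows of $\del_t,\del_\theta,r\del_r$ preserve $\cZ_0$, and the commutators of these fields with $\D$ are first-order operators with smooth coefficients. Taking difference quotients and inducting, all derivatives of a cut-off of $\Phi_0$ along these fields lie in $H^1$. They therefore lie in $L^2(dt\,d\theta\,dr/r)$. Sobolev embedding in $(t,\theta,\log r)$ gives $\Phi_0\in\cA^0$.

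Now apply Lemma \ref{local}(a) with $s=-\frac14,\frac34,\dots$, subtracting $\widehat\Phi[v_n,n]$ at each step. This gives $\Phi_0\sim\sum_{n\geq0}\widehat\Phi[v_n,n]$. In particular, $|\Phi_0|$ is H\"older continuous and Taubes's result applies.

Suppose all coefficients vanish at $t_0$. Then $\Phi_0(t_0,\cdot)$ and its normal derivatives are $O(r^N)$ for all $N$. Since $p_0$ is invertible, the Dirac equation shows inductively that the same holds for every $\del_t^k\Phi_0(t_0,\cdot)$. The derivatives $\del_t^k\Phi_0$ are bounded, so Taylor's theorem gives $|\Phi_0|\leq C_N(r^N+|t-t_0|^N)$ for all $N$. This is impossible. In particular some $v_n\not\equiv0$, and the first such term gives $m$ and $v$.
\end{proof}

\subsection{Reconstructing $\mathrm{Spin}^c$ Structures}\label{spinc}

If $d_i\equiv m_i\pmod2$, multiplication by $e^{-id_i\theta/2}$ turns sections of $\ell\otimes\C$ near $\cZ_i$ into functions that are single-valued in $\theta$. This defines the extension $L_{\mathbf d}$. In the resulting frame, $A_0=\frac{d_i}2d\theta$, and a section $\alpha$ of $W\otimes\ell$ has components $e^{-id_i\theta/2}(\alpha,J\alpha)$. The unit section of $\ell^2$ becomes $e^{-id_i\theta}$, which gives the stated formula for $c_1(L_{\mathbf d}^2)$. Reversing the orientation of $\cZ_i$ has the same effect as changing the sign of $d_i$.

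\section{De-Singularized Configurations}\label{desing}

In Sections \ref{desing}--\ref{ift}, the spinor $\Phi_0$ is non-degenerate and $L=L_{(1,\dots,1)}$. We shrink $U$ to a ball with closure disjoint from $\cZ_0$ and set
\[
\delta=\e^{2/3}.
\]
Constants are independent of $\e$. If $\cZ_0=\emptyset$, take $r=1$ and ignore all statements about tubes.

\subsection{Dimensional Reduction}

By \cite[\S3]{MSWW}, there is a radial solution $H$ of $\Delta H=r\sinh2H$ on $\C-\{0\}$ with the following properties, where $\Delta=\del_x^2+\del_y^2$. The function $h=H+\frac12\log r$ is smooth on $\C$, and $H$ and its derivatives are $O(e^{-cr^{3/2}})$ at infinity. With $\mathbf e=(1,0)\in\C^2$, put
\[
\Psi^H=(\alpha^H,\beta^H)=(e^h\mathbf e,\ e^{-h}\overline z\,J\mathbf e),\qquad A^H=h_x\,dy-h_y\,dx .
\]
Then $\delbar_{A^H}=e^h\delbar e^{-h}$ and $\del_{A^H}=e^{-h}\del e^h$. The vectors $\alpha^H,\beta^H$ are Hermitian orthogonal, and $\Delta h=\frac12(|\alpha^H|^2-|\beta^H|^2)$. Hence $(\Psi^H,A^H)$ is a smooth $t$-independent solution of \eqref{SW} on flat $S^1\times\C$. It satisfies $|\Psi^H|^2\asymp e^{2h}\asymp1+r$.

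Let $\Psi^\delta(z)=\delta^{-1}\Psi^H(z/\delta)$, and let $A^\delta$ be the pullback of $A^H$ by $z\mapsto z/\delta$. This is again a solution. It is asymptotic to the singular solution $(\Psi^\infty,A_0)$, where $\Psi^\infty=\e^{-1}z^{1/2}\mathbf e\in\Gamma(W\otimes\ell)$. More precisely, $(\psi^\delta,a^\delta)=(\Psi^\delta-\Psi^\infty,A^\delta-A_0)$ satisfies
\begin{equation}\label{decay}
|\nabla^k(\psi^\delta,a^\delta)|\leq C_k\delta^{-1-k}e^{-2r/\delta}\qquad\text{for }r\geq\delta .
\end{equation}

\subsection{De-Singularization on $Y$}

Near each component, $\Phi_0=v(t)z^{1/2}+\Phi'$ with $\Phi'\in\cA^{3/2}$ and $v$ nowhere zero. Put $\lambda=|v|^{2/3}$. After a $t$-dependent rotation of the frame of $E$, we have $v=\lambda^{3/2}\mathbf e$. If $v$ is antiperiodic in $t$, then so is this rotation, and all components become periodic.

Now replace the coordinates $(t,z)$ by $(\int\lambda\,dt,\ \lambda z)$, keeping the frame $e_k$. \emph{Until the end of Section \ref{ift}, the symbols $t,z,r$ refer to these new coordinates.} In them,
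\begin{equation}\label{coords}
(e_1,e_2,e_3)=\lambda(\del_t,\del_x,\del_y)+O(r),\qquad \e^{-1}\Phi_0=\lambda\Psi^\infty+\e^{-1}\Phi',\qquad\Phi'\in\cA^{3/2}.
\end{equation}
Fix $r_0$ so that the tubes $N=\{r<5r_0\}$ are embedded and miss $U$. Put $\chi_0=\chi(r/r_0)$ and $R=(r^2+\delta^2)^{1/2}$.

\begin{defn}
The {\bf de-singularized configuration} is
\[
\Psi^\circ=\e^{-1}\big(\Phi_0-\chi(r/\delta)\Phi'\big)+\chi_0\lambda\psi^\delta,\qquad A^\circ=A_0+\chi_0a^\delta .
\]
We write $\cL_\e$ and $\cE_\e$ for its linearization and its error.
\end{defn}

On $r\leq r_0$ this configuration equals $(\lambda\Psi^\delta+\e^{-1}(1-\chi(r/\delta))\Phi',A^\delta)$, so it is smooth. This formula, \eqref{decay} and non-degeneracy give
\begin{equation}\label{bounds}
|\Psi^\circ|\asymp\e^{-1}R^{1/2},\qquad|\nabla_{A^\circ}\Psi^\circ|\leq C\e^{-1}R^{-1/2},\qquad|F_{A^\circ}|\leq CR^{-2}.
\end{equation}
The same bounds hold for $(\Psi^\delta,A^\delta)$ on $S^1\times\C$. Thus Lemma \ref{weighted} applies to both configurations, uniformly in $\e$. For $r\geq\delta$, the spinors $\Psi^\circ$ and $\Psi^\delta$ differ from $\e^{-1}\Phi_0$ and $\Psi^\infty$ by $O(R^{-1})$. So in both cases \eqref{mass} gives
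\begin{equation}\label{massive}
\e^{-1}r^{1/2}|\xi^\im|\leq C[\xi]\qquad\text{for }r\geq\delta .
\end{equation}

\subsection{Calculation of Error}

\begin{lm}\label{error}
The error $\cE_\e$ is supported in $r\leq2r_0$, and $|\cE_\e|+|\del_t\cE_\e|\leq C\delta^{-1}e^{-r/\delta}$.
\end{lm}
\begin{proof}
For $r\geq2r_0$ the configuration is the exact solution $(\e^{-1}\Phi_0,A_0)$. For $r_0\leq r\leq2r_0$ the bound follows from \eqref{decay}.

For $r\leq2\delta$, the difference $\Psi^\circ-\lambda\Psi^\delta$ is $O(1)$ with derivative $O(\delta^{-1})$, so it contributes $O(\delta^{-1})$. By \eqref{coords}, the error of $(\lambda\Psi^\delta,A^\delta)$ is $\lambda^2$ times the flat error of $(\Psi^\delta,A^\delta)$, which is zero, plus
\[
O\big(|\Psi^\delta|+r|\nabla_{A^\delta}\Psi^\delta|+r|F_{A^\delta}|\big)=O(\delta^{-1}).
\]

For $2\delta\leq r\leq r_0$, subtracting the equations for $(\e^{-1}\Phi_0,A_0)$ gives
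\[
\cE_\e=\Big(\D_{A^\delta}(\lambda\psi^\delta)+i\gamma(a^\delta)\e^{-1}\Phi_0,\ \ 0,\ \ \star da^\delta+\mu(\lambda\psi^\delta,\e^{-1}\Phi_0+\tfrac12\lambda\psi^\delta)\Big).
\]
Substitute the leading terms of \eqref{coords}, and drop $d\lambda$ and the connection matrices of $W$. The result is $\lambda^2$ times the difference of the flat errors of $(\Psi^\delta,A^\delta)$ and $(\Psi^\infty,A_0)$, so it vanishes. The neglected terms are bounded by
\[
C\Big(|\psi^\delta|+r|\nabla(\psi^\delta,a^\delta)|+r|(\psi^\delta,a^\delta)|\big(|\Psi^\infty|+|\psi^\delta|\big)\Big)\leq C\delta^{-1}e^{-r/\delta}.
\]

The model configurations are independent of $t$, and $\del_t$ preserves $\cA^{3/2}$ and the smooth $O(r)$ coefficients. So the same bounds hold for $\del_t\cE_\e$.
\end{proof}

\section{The Normal Operator}\label{normal}

The linearization at $(\Psi^\delta,A^\delta)$ on flat $S^1\times\C$ has the form
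\[
\cL^{\rm mod}=\mathbf c_1\del_t+\cN_\delta ,
\]
where the {\bf normal operator} $\cN_\delta$ acts on $\C$ and is independent of $t$. Write $[\xi]_\perp$ for the quantity $[\xi]$ formed from $(\Psi^\delta,A^\delta)$ with the $t$-derivative omitted.

\begin{prop}\label{normalprop}
Let $0<\nu<\frac12$. For compactly supported $\xi\in H^1(\C)$,
\begin{equation}\label{normalest}
\|R^{1-\nu}[\xi]_\perp\|\leq C\|R^{1-\nu}\cN_\delta\xi\| .
\end{equation}
Moreover, there is a linear map $\mathcal G_\delta$ with $\cN_\delta\mathcal G_\delta f=f$ and $\|R^\nu[\mathcal G_\delta f]_\perp\|\leq C\|R^\nu f\|$. The constants do not depend on $\delta$.
\end{prop}
\begin{proof}
Both statements are scale invariant, so take $\delta=1$ and write $\cN=\cN_1$. Put $\|\xi\|_*=\|R^{1-\nu}[\xi]_\perp\|$.

\medskip\noindent{\bf Step 1: The estimate up to a compact term.} Let $\alpha=\sum_{n\in\frac12+\Z}\alpha_n(r)e^{in\theta}$ be compactly supported in $\C-\{0\}$. Integration by parts gives
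\[
\|2r^{1-\nu}\delbar\alpha\|^2=2\pi\sum_n\int\big|\big(r\del_r-(n+1-\nu)\big)(r^{1-\nu}\alpha_n)\big|^2\frac{dr}r\geq(\tfrac12-\nu)^2\|r^{-\nu}\alpha\|^2 .
\]
Apply this to $(1-\chi(r))\ph^\re$. By \eqref{mass} and \eqref{decay}, $\D_\perp\ph^\re=(\cN\xi)^\re+O(e^{-r}|\xi|)$ for $r\geq1$. Hence
\[
\|R^{-\nu}\ph^\re\|\leq C\big(\|R^{1-\nu}\cN\xi\|+\|e^{-r/2}\xi\|\big).
\]
By \eqref{massive}, $\|R^{-\nu}\xi^\im\|_{L^2(r\geq\Lambda)}\leq C\Lambda^{-3/2}\|\xi\|_*$. Insert both bounds in Lemma \ref{weighted} with $s=1-\nu$. For large $\Lambda$ the contributions of $\xi^\im$ and $e^{-r/2}\xi$ from $r\geq\Lambda$ can be absorbed, leaving
\begin{equation}\label{compactterm}
\|\xi\|_*\leq C\big(\|R^{1-\nu}\cN\xi\|+\|\xi\|_{L^2(r\leq\Lambda)}\big).
\end{equation}

\noindent{\bf Step 2: Injectivity.} Suppose $\cN\xi=0$ and $\|\xi\|_*<\infty$. Write $\ph=(\alpha,\beta)$ and $a'=a_1dt+a_2dx+a_3dy$. Then $R^{-\nu}\ph\in L^2$ and $R^{3/2-\nu}a\in L^2$, so $a\in L^2\cap L^{4/3}$.

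For $c=1$ or $c=dt$ we have $\sum_{k=2,3}\gamma_k\gamma(c)\nabla_k\Psi^H=\pm\gamma(c)\D_{A^H}\Psi^H=0$. The corresponding components of the last term in \eqref{weitz} therefore vanish. So $a_0$ and $a_1$ are $L^2$ solutions of $\Delta f=|\Psi^H|^2f$, and integration by parts shows that they are zero.

Use $\mathcal C$ to solve $2\delbar k=-i(a_2+ia_3)$. By the Hardy-Littlewood-Sobolev inequality, $k\in L^4$. The spinor components of $\cN\xi=0$ read $\delbar_{A^H}(\alpha-k\alpha^H)=0$ and $\del_{A^H}(\beta+\overline k\beta^H)=0$. Thus
\[
\alpha=k\alpha^H+e^hf_1,\qquad\beta=-\overline k\beta^H+e^{-h}\overline{f_2}
\]
with $f_1,f_2$ entire. Now $f_1=e^{-h}\alpha-k\mathbf e$ lies in $L^2+L^4$, so $f_1=0$. It follows that $|k|=e^{-h}|\alpha|\in L^2$ and $|k\beta^H|\leq C|\alpha|$. Therefore $R^{-\nu-1/2}f_2\in L^2$. Since $\nu+\frac12<1$, the mean value inequality forces $f_2=0$.

Finally, the $0$-form and $dt$ components of $\cN\xi=0$ now read
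\[
\del_xa_2+\del_ya_3=-|\Psi^H|^2\,\im\,k,\qquad\del_xa_3-\del_ya_2=|\Psi^H|^2\,\re\,k .
\]
Together they say $\Delta k=|\Psi^H|^2k$. So $k=0$, and hence $\xi=0$.

\medskip\noindent{\bf Step 3: Conclusion.} If \eqref{normalest} failed, there would be $\xi_n$ with $\|\xi_n\|_*=1$ and $\|R^{1-\nu}\cN\xi_n\|\to0$. By \eqref{compactterm} and Rellich's lemma, a subsequence would have a non-zero weak limit. This contradicts Step 2.

By \eqref{normalest}, $|\langle f,\xi\rangle|\leq C\|R^\nu f\|\,\|R^{1-\nu}\cN\xi\|$ for test sections $\xi$. The Riesz representation theorem gives a weak solution $\eta=\mathcal G_1f$ of $\cN\eta=f$, linear in $f$, with $\|R^{\nu-1}\eta\|\leq C\|R^\nu f\|$. It lies in $H^1_{loc}$. Apply Lemma \ref{weighted} with $s=\nu$ to $\chi(r/\Lambda)\eta$ and let $\Lambda\to\infty$.
\end{proof}

\section{The Linearization}\label{linear}

Over $N$, we identify sections on $Y$ with sections on $S^1\times\C$ through their components in the orthonormal frames. The two volume forms are comparable there.

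\begin{lm}\label{compare}
On $N$ one has $[\xi]\asymp|\del_t\xi|+[\xi]_\perp$ and $|(\cL_\e-\lambda\cL^{\rm mod})\xi|\leq CR[\xi]$.
\end{lm}
\begin{proof}
By \eqref{coords}, the Dirac parts of the two operators differ by $O(r|\nabla_{A^\circ}\xi|+|\xi|)$. Up to an exponentially small term, $\Psi^\circ-\lambda\Psi^\delta=\e^{-1}(1-\chi(r/\delta))\Phi'$. This is a section of $W\otimes\ell$ supported in $r\geq\delta$. By \eqref{mass}, it changes $M\xi$ by at most $C\e^{-1}r^{3/2}|\xi^\im|$. By \eqref{massive}, this is bounded by both $Cr[\xi]$ and $Cr[\xi]_\perp$. Both assertions follow.
\end{proof}

Write $\|\xi\|_\cL=\|\cL_\e\xi\|+\|\xi\|$ for the graph norm.

\begin{prop}\label{uniform}
For $0<\nu<\frac12$ and $\xi\in H^1(Y)$,
\[
\|R^{1-\nu}[\xi]\|+\|\del_t(\chi_0\xi)\|\leq C\|\xi\|_\cL,\qquad\|\xi\|_{L^4}\leq C\delta^{(3\nu-2)/4}\|\xi\|_\cL .
\]
\end{prop}
\begin{proof}
Normalize $\|\xi\|_\cL=1$. Lemma \ref{weighted} with $s=1$ gives $\|R[\xi]\|\leq C$. Lemma \ref{compare} then gives $\|\cL^{\rm mod}(\chi_0\xi)\|\leq C$. The operator $\cN_\delta$ is independent of $t$, and by \eqref{weitz} it anticommutes with $\mathbf c_1$. So on $S^1\times\C$,
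\[
\|\del_t(\chi_0\xi)\|^2+\|\cN_\delta(\chi_0\xi)\|^2=\|\cL^{\rm mod}(\chi_0\xi)\|^2\leq C .
\]
Apply \eqref{normalest} on each normal plane, noting that $R^{1-\nu}$ is bounded on the support of $\chi_0$. This gives $\|R^{-\nu}\xi\|\leq C$. Lemma \ref{weighted} with $s=1-\nu$ completes the first estimate.

For the second, take a dyadic partition of unity $\psi_j(R)$ on $N$, with $R\asymp R_j=2^j\delta$ and $|d\psi_j|\leq C/R_j$ on the support of $\psi_j$. By the first estimate, $f_j=\psi_j|\chi_0\xi|$ satisfies
\[
\|f_j\|\leq CR_j^\nu,\qquad\|\nabla_{x,y}f_j\|\leq CR_j^{\nu-1},\qquad\|\del_tf_j\|\leq C .
\]
Therefore $\sup_t\|f_j(t)\|^2_{L^2(\C)}\leq C\|f_j\|(\|f_j\|+\|\del_tf_j\|)\leq CR_j^\nu$. Ladyzhenskaya's inequality
\begin{equation}\label{lady}
\|f\|_{L^4(\C)}^4\leq C\|f\|^2_{L^2(\C)}\|\nabla f\|^2_{L^2(\C)}
\end{equation}
now gives $\int f_j^4\leq CR_j^{3\nu-2}$. The sum over $j\geq0$ is at most $C\delta^{3\nu-2}$. On $r\geq r_0$, use the ordinary Sobolev inequality.
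\end{proof}

\begin{proof}[Proof of Theorem \ref{mainc}]
The inequality is contained in Proposition \ref{uniform}. Write $\mathcal Bb=(\gamma(b)\Phi_0,0)$, and let $b_1,b_2,\dots$ be $L^2$-dense in $\Omega^1_c(U;\su(E))$. We claim that for some $n$ and all $\e<1/n$,
\begin{equation}\label{observe}
\|\xi\|\leq n\Big(\|\cL_\e\xi\|+\sum_{j\leq n}|\langle\xi,\mathcal Bb_j\rangle|\Big).
\end{equation}

Suppose not. Then there are $\e_n\to0$ and $\xi_n$ of unit $L^2$ norm violating \eqref{observe}. By Proposition \ref{uniform}, the $\xi_n$ are bounded in $H^1_{loc}(Y-\cZ_0)$, and $\int_{r<\rho}|\xi_n|^2\leq C(\rho+\e_n^{2/3})^{2\nu}$. A subsequence therefore converges in $L^2(Y)$ to some $\xi$ with $\|\xi\|=1$.

By \eqref{massive}, $\xi^\im=0$. Taking the real part of $\cL_{\e_n}\xi_n\to0$ and using \eqref{mass} and \eqref{decay} gives $\D\ph^\re=0$ on $Y-\cZ_0$. Also $\xi$ is orthogonal to every $\mathcal Bb_j$, so $\ph^\re=0$ on $U$ by Lemma \ref{division}. Unique continuation gives $\xi=0$, a contradiction.

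Let $V$ be the span of $b_1,\dots,b_n$. By \eqref{observe} and duality, every $f\in L^2$ can be written as $\cL_\e\xi+\mathcal Bb$, with $(\xi,b)\in L^2\oplus V$ linear in $f$ and $\|\xi\|+|b|\leq C\|f\|$. By elliptic regularity $\xi\in H^1$, and the equation gives
\begin{equation}\label{inverse}
\|\xi\|_\cL+|b|\leq C\|f\| .
\end{equation}
\end{proof}

\section{Implicit Function Theorem}\label{ift}

We now prove Theorem \ref{maina}. Fix $\nu\in(\frac25,\frac12)$ with $\frac23\nu\geq\frac13-\kappa$. Lemma \ref{error} only gives $\|\cE_\e\|=O(1)$, so we first correct the error in each normal plane.

\begin{lm}\label{correction}
There is $\xi_1\in H^1(Y)$ with
\[
\|\cE_\e+\cL_\e\xi_1\|+\|R^\nu[\xi_1]\|+\|\xi_1\|_{L^4}\leq C\delta^\nu .
\]
\end{lm}
\begin{proof}
On each normal plane let $\eta=\mathcal G_\delta(\lambda^{-1}\cE_\e)$, and put $\xi_1=-\chi(r/2r_0)\eta$. The map $\mathcal G_\delta$ commutes with $\del_t$. So Lemma \ref{error} and Proposition \ref{normalprop} give, for every $t$,
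\[
\|R^\nu[\eta]_\perp\|_{L^2(\C)}+\|R^\nu[\del_t\eta]_\perp\|_{L^2(\C)}\leq C\delta^\nu .
\]
This bounds $\|R^\nu[\xi_1]\|$. The cut-off equals 1 on the support of $\cE_\e$, so Lemma \ref{compare} gives $|\cE_\e+\cL_\e\xi_1|\leq C(R[\eta]_\perp+|\del_t\eta|)$ on $N$. This bounds the first term. Finally, \eqref{lady} gives $\int_\C|\psi_j\xi_1|^4\leq C\delta^{4\nu}R_j^{2-4\nu}$ for every $t$. Since $\nu<\frac12$, the sum over the indices with $R_j\leq C$ is at most $C\delta^{4\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maina}]
{\bf Step 1: Existence.} We look for $\zeta=(\ph,a)$ and $b\in V$ with
\begin{equation}\label{tosolve}
\cE_\e+\cL_\e\zeta+Q(\zeta,\zeta)+\mathcal Bb+\e\gamma(b)\ph=0 .
\end{equation}
Since $\e\Psi^\circ=\Phi_0$ on $U$, this is the vanishing of \eqref{extended} for the connection $B_\e=B_0+\e b$.

For $f\in L^2$, let $(\xi,b)$ be as in \eqref{inverse} and put $\zeta=\xi_1+\xi$. Then \eqref{tosolve} becomes
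\[
f=\mathcal T(f):=-(\cE_\e+\cL_\e\xi_1)-Q(\zeta,\zeta)-\e\gamma(b)\ph .
\]
By Lemma \ref{correction}, $\|\mathcal T(0)\|\leq C_1\delta^\nu$. On the ball $\|f\|\leq2C_1\delta^\nu$, Proposition \ref{uniform} gives $\|\zeta\|_{L^4}\leq C\delta^{(7\nu-2)/4}$. The Lipschitz constant of $\mathcal T$ on this ball is therefore at most
\[
C\delta^{(7\nu-2)/4}\delta^{(3\nu-2)/4}+C\e=C\delta^{(5\nu-2)/2}+C\e .
\]
This tends to 0 because $\nu>\frac25$. So $\mathcal T$ has a fixed point for small $\e$. The resulting solution of \eqref{tosolve} satisfies
\begin{equation}\label{size}
|b|+\|\zeta\|+\|R^{1-\nu}[\zeta]\|\leq C\delta^\nu,\qquad\|\zeta\|_{L^4}\to0 .
\end{equation}
It is smooth by elliptic regularity.

Put $(\Psi_\e,A_\e)=(\Psi^\circ+\ph,A^\circ+a')$. Since $|\e\Psi^\circ|^2-|\Phi_0|^2=O(\delta e^{-r/\delta})$, we have $\|\Psi^\circ\|=\e^{-1}+O(\e)$. Together with \eqref{size}, this proves (i). In particular $\Psi_\e\not\equiv0$, so $(\Psi_\e,A_\e)$ is a monopole by the observation following \eqref{extended}.

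\medskip\noindent{\bf Step 2: Convergence away from $\cZ_0$} (compare \cite{P4}). On a compact subset of $Y-\cZ_0$, the operator $\cL_\e$ equals $\mathcal D_{A_0}+\e^{-1}M_{\Phi_0}$ up to exponentially small terms, and $\cE_\e$ is exponentially small in every $C^k$ norm. For $\eta$ supported in such a set,
\[
\|\eta\|_{H^{k+1}}+\e^{-1}\|\eta^\im\|_{H^k}\leq C_k\big(\|\cL_\e\eta\|_{H^k}+\|\eta\|\big).
\]
For $k=0$ this follows from Lemma \ref{weighted} and \eqref{massive}. For larger $k$ it follows by induction, since by \eqref{mass} the derivatives of $M_{\Phi_0}$ act only on $\eta^\im$.

By \eqref{size}, $\zeta=O(\delta^\nu)$ in $H^1_{loc}(Y-\cZ_0)$. Suppose this holds in $H^k_{loc}$ for some $k\geq1$, and take $\eta=\psi\zeta$ for a cut-off $\psi$. The multiplication $H^k\times H^{k+1}\to H^k$ is bounded, so \eqref{tosolve} gives
\[
\|\cL_\e\eta\|_{H^k}\leq C\delta^\nu+C\delta^\nu\|\eta\|_{H^{k+1}} .
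\]
The last term can be absorbed. By induction, $\zeta=O(\delta^\nu)$ and $\zeta^\im=O(\e\delta^\nu)$ in every $H^k_{loc}$. This proves (ii).

\medskip\noindent{\bf Step 3: Behavior along $\cZ_0$.} Fix a smooth reference connection on $L$. It differs from $A^\circ$ by $O(\delta^{-1})$. The $L^4$ elliptic estimate applied to \eqref{tosolve} gives
\[
\|\zeta\|_{W^{1,4}}\leq C\big(\delta^{-1}+\e^{-1}\|\zeta\|_{L^4}+\|\zeta\|_{L^4}\|\zeta\|_{C^0}\big).
\]
Since $W^{1,4}\subset C^0$, the last term can be absorbed. Hence $\e\|\zeta\|_{W^{1,4}}\to0$, and $|\e\Psi_\e|\to|\Phi_0|$ uniformly. By Kato's inequality and \eqref{bounds}, $d|\e\Psi_\e|$ is bounded in $L^p$ for each $p<4$. Morrey's inequality and interpolation then give convergence in $C^{0,1/5}$.

Finally, if $\cZ_0\neq\emptyset$ then $\|F_{A^\circ}\|\asymp\delta^{-1}$ by scaling, while $\|da'\|\leq C\delta^{2\nu-1}$ by \eqref{size}. This proves (iii).
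\end{proof}

\section{Degenerate Spinors}\label{degenerate}

Return to the coordinates of Section \ref{singular}, and let $\Phi_0$ and $\mathbf d$ be as in Theorem \ref{mainb}. If $d_i=0$, then $\ell$ and $\Phi_0$ extend smoothly across $\cZ_i$, and we delete this component. After changing orientations, we may assume $1\leq d_i\leq m_i$ for all $i$.

We say that a sequence of $\Z_2$-harmonic spinors $\Phi_n$, with line bundles $\ell_n$ and connections $B_n$, {\bf approximates} $\Phi_0$ if the following hold:
\begin{itemize}
\item $B_n\to B_0$ in $C^\infty(Y)$;
\item the link of $\Phi_n$ lies in a tube about $\cZ_0$ of radius tending to 0, outside of which $\ell_n=\ell$;
\item $\Phi_n\to\Phi_0$ in $C^\infty_{loc}(Y-\cZ_0)$ and $|\Phi_n|\to|\Phi_0|$ in $C^{0,1/5}(Y)$.
\end{itemize}
Approximations can be composed by a diagonal argument. We omit the final division by the $L^2$ norm, which tends to 1.

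\begin{thm}\label{density}
The spinor $\Phi_0$ is approximated by non-degenerate $\Z_2$-harmonic spinors whose links consist of $d_i$ parallel copies of each $\cZ_i$. If all $d_i=1$, the link is $\cZ_0$ itself.
\end{thm}

We will use the following fact twice. If $\Omega\subset Y-\cZ_0$ is open and not dense, then
\begin{equation}\label{coercive}
\|u\|_{H^1}\leq C\|\D u\|\qquad\text{for }u\in H^1_0(\Omega).
\end{equation}
This follows from the Lichnerowicz formula, Rellich's lemma and unique continuation. Rellich's lemma holds for twisted sections because the $H^1$ norm controls the $L^6$ norm of $|u|$, which prevents concentration along $\cZ_0$.

\subsection{The Thin Set}

\begin{lm}\label{thin}
There is $M>0$ such that the set $\{|\Phi_0|<r^M\}$ occupies a fraction $o(1)$ of the annulus $\{t\}\times\{\rho\leq r\leq2\rho\}$ as $\rho\to0$, uniformly in $t$.
\end{lm}
\begin{proof}
It suffices to treat one component. Let $\Sigma_t(z)$ be the sum of the terms with $k\leq k_0$ in the expansion of $\Phi_0$, where $k_0\in\Gamma$. Then $\Phi_0-\Sigma_t=O(r^{k_0+3/4})$. By Proposition \ref{expansion} and compactness, we can choose $k_0$ so that $\Sigma_t\neq0$ for every $t$.

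The $\Sigma_t$ lie in a finite-dimensional, dilation-invariant space $\mathcal P$ spanned by functions $r^k(\log r)^pe^{il\theta}$ with $k\leq k_0$. Dilation by $\rho^{-1}$ has norm $O(\rho^{-k_0-1/8})$ on $\mathcal P$. Hence $\|\Sigma_t(\rho\,\cdot)\|_{\mathcal P}\geq c\rho^{k_0+1/8}$.

Take $M=k_0+\frac14$, and let $F\in\mathcal P$ be $\Sigma_t(\rho\,\cdot)$ divided by its norm. After rescaling to $1\leq r\leq2$, the set in question lies in $\{|F|\leq C\rho^{1/8}\}$. Non-zero elements of $\mathcal P$ are real analytic, so their zero sets have measure zero. By compactness of the unit sphere of $\mathcal P$, the measure of this sublevel set tends to 0 uniformly in $F$.
\end{proof}

Fix $c_0\in(0,\frac13)$ so small that $\Omega=\{|\Phi_0|<3c_0r^M\}\subset Y-\cZ_0$ is not dense.

\begin{lm}\label{solvethin}
For every flat section $f$ on $Y-\cZ_0$, there is a flat section $\psi$ with $\D\psi=f$ on $\{|\Phi_0|<c_0r^M\}$.
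\end{lm}
\begin{proof}
Suppose that a function $u$ on the annulus $1\leq r\leq2$ vanishes outside a set of measure $\eta$. Then $\|u\|\leq\eta^{1/4}\|u\|_{L^4}\leq C\eta^{1/4}(\|du\|+\|u\|)$. Rescale this to dyadic annuli, sum, and integrate in $t$. By Lemma \ref{thin} and Kato's inequality, for each $\eta>0$ there is $r_\eta>0$ with
\begin{equation}\label{hardy}
\int_{r<r_\eta}r^{-2}|u|^2\leq\eta\|\nabla u\|^2\qquad\text{for }u\in H^1_0(\Omega).
\end{equation}

By \eqref{coercive}, there is $u\in H^1_0(\Omega)$ with $\D^2u=f$ weakly in $\Omega$. We estimate it by Agmon's method. Let $w=(r+\tau)^{-n}$ with $\tau>0$, and test the equation against $w^2u$. This gives
\[
\|\D(wu)\|^2=\langle wf,wu\rangle+\||dw|u\|^2 .
\]
Hence $\|\nabla(wu)\|^2\leq C\|r^{-n}f\|^2+C_n\|wu/r\|^2$. By \eqref{hardy} with $\eta$ small, the part of the last term coming from $r<r_\eta$ can be absorbed. The remaining part is bounded independently of $\tau$. Letting $\tau\to0$ shows that $r^{-n}u\in L^2$ for every $n$.

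Since $|\nabla\Phi_0|\leq Cr^{-1}$, every point where $|\Phi_0|\leq2c_0r^M$ is the center of a ball of radius $cr^{M+1}$ contained in $\Omega$. Interior estimates on these balls lose only powers of $r$. So at these points $u$ and all its derivatives are $O(r^n)$ for every $n$. Take
\[
\psi=\chi\big(|\Phi_0|/c_0r^M\big)\,\D u .
\]
The derivatives of the cut-off grow at most polynomially in $1/r$, so $\psi$ is flat.
\end{proof}

\subsection{Perturbing the Leading Coefficient}

\begin{prop}\label{constantorder}
The spinor $\Phi_0$ is approximated by $\Z_2$-harmonic spinors $\Phi$, with the same link and line bundle, that have no zeros on $Y-\cZ_0$ and satisfy $|\Phi|\asymp r^{d_i/2}$ near each $\cZ_i$.
\end{prop}
\begin{proof}
{\bf Step 1: Near the link.} For each $i$, choose finitely many functions $v(t)$ whose values span $\C^2$ over $\R$ at every $t$. Cut off the sections $\widehat\Phi[v,d_i/2]$ and correct them by Lemma \ref{solvethin}. We obtain $\phi_1,\dots,\phi_n$ with the same leading terms, such that each $\D\phi_j$ is flat and supported in $\{|\Phi_0|\geq c_0r^M\}$. For $s\in\R^n$ with $|s|\leq\sigma\leq1$, put
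\[
\Phi_s=\Phi_0+\sum_js_j\phi_j .
\]

Near $\cZ_i$, consider $F_s=r^{-d_i/2}\Phi_s$. Since $d_i\leq m_i$, this is a smooth function of $(t,\theta)$ plus an element of $\cA^{3/4}$. It is therefore Lipschitz in $(t,\theta)$ and $\frac34$-H\"older in $r$, uniformly in $s$. On a small tube $r\leq r_1$, the affine maps $s\mapsto F_s(t,r,\theta)\in\R^4$ are uniformly surjective.

Choose a net in this tube with spacing $\tau$ in $t$ and $\theta$, and $\tau^{4/3}$ in $r$. It has $O(\tau^{-10/3})$ points. If $|F_s|<\tau$ somewhere, then $|F_s|\leq C\tau$ at a point of the net. The set of such $s$ therefore has measure $O(\tau^{-10/3}\tau^4\sigma^{n-4})$. For $\tau=\sigma^7$ this is $o(\sigma^n)$. So for every small $\sigma$ there is $s$ with $|s|\leq\sigma$ such that, near every $\cZ_i$,
\begin{equation}\label{lower}
|\Phi_s|\geq\sigma^7r^{d_i/2}\qquad\text{for }r\leq r_1 .
\end{equation}

We claim that $|\Phi_s|\geq cr^{M'}$ on the support of $\D\Phi_s$, with $c$ and $M'$ independent of $\sigma$. On that support $|\Phi_0|\geq c_0r^M$, and $|\Phi_s-\Phi_0|\leq C\sigma$. Where $C\sigma\leq\frac12c_0r^M$, the claim is immediate. Elsewhere $\sigma\geq cr^M$. For small $\sigma$ this forces $r\leq r_1$, and \eqref{lower} gives $|\Phi_s|\geq cr^{7M+d_i/2}$.

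Let $b=\mathbf b(\Phi_s,\D\Phi_s)$, defined to be zero off the support of $\D\Phi_s$. The section $\D\Phi_s$ is $O(\sigma)$ in $\cA^\infty$, and $\Phi_s$ is bounded in $\cA^{1/2}$. By the claim, $b$ is also $O(\sigma)$ in $\cA^\infty$. So $b$ extends smoothly to $Y$ and tends to 0 in $C^\infty(Y)$ as $\sigma\to0$. By \eqref{absorb}, $\Phi_s$ is harmonic for $B_0+b$. Since $\Phi_s\to\Phi_0$ in $\cA^{1/2}$, these spinors approximate $\Phi_0$.

\medskip\noindent{\bf Step 2: Away from the link.} By Step 1 we may assume that $|\Phi_0|\asymp r^{d_i/2}$ near each $\cZ_i$. The zero set $K$ of $\Phi_0$ in $Y-\cZ_0$ is then compact. Let $\Omega'\Subset Y-\cZ_0$ be an open neighborhood of $K$ that is not dense. We claim that the $L^2$ harmonic sections on $\Omega'$ span the fiber at each $p\in\Omega'$.

This is the usual duality argument behind Runge approximation. Suppose a vector $w$ in the fiber at $p$ is orthogonal to all their values, and let $\delta_p$ be the Dirac mass at $p$. A parametrix gives a distribution $G$, compactly supported in $\Omega'$, with $\D G=w\delta_p-f$ and $f\in C_c^\infty(\Omega')$. Then $f$ is orthogonal to all $L^2$ harmonic sections on $\Omega'$. By \eqref{coercive}, $f=\D u$ for some $u\in H^1_0(\Omega')$. The distribution $G+u$ is harmonic away from $p$ and vanishes outside $\Omega'$, so it is supported at $p$ by unique continuation. An elliptic first-order operator raises the order of a non-zero distribution supported at a point. Since $\D(G+u)=w\delta_p$, it follows that $w=0$.

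Choose finitely many such sections $\phi'_j$ that span every fiber over a neighborhood of $K$. Choose $\psi\in C_c^\infty(\Omega')$ equal to 1 near $K$. Since $W$ has rank $4>3$, Sard's theorem shows that $\Phi_0+\psi\sum s_j\phi'_j$ has no zeros in $Y-\cZ_0$ for almost every small $s$. Its image under $\D$ is $O(|s|)$ and is supported in a fixed compact set on which $\Phi_0\neq0$. Now apply \eqref{absorb} once more.
\end{proof}

This proves Theorem \ref{density} when all $d_i=1$. That case already suffices to answer Question \ref{question} for smooth links.

\subsection{Splitting a Component}

\begin{prop}\label{split}
Let $\Phi$ be a $\Z_2$-harmonic spinor with no zeros off its link. Suppose that $|\Phi|\asymp r^{m/2}$ near one component, where $m\geq2$. Then $\Phi$ is approximated by $\Z_2$-harmonic spinors for which this component is replaced by $m$ parallel copies. They vanish to order exactly $\frac12$ at every point of these copies, have no zeros off their links, and equal $\Phi$ near the other components.
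\end{prop}
\begin{proof}
By Proposition \ref{expansion}, $\Phi\in v(t)z^{m/2}+\cA^{m/2+3/4}$ with $v$ nowhere zero. For small $s\geq0$, put $q=z^m-s^m$. In this proof $R=(r^2+s^2)^{1/2}$, and $\varrho$ is the distance from $z$ to the set of roots $\omega$ of $q$. The new components will be the curves $\{z=\omega\}$. Inside the tube, sections will have the monodromy of $q^{1/2}$. For $r>s$, the formula $q^{1/2}=z^{m/2}(1-s^m/z^m)^{1/2}$ identifies the new line bundle with $\ell$.

For a family $u_s$ and a weight $\mathsf w$, write $u_s=\cO(\mathsf w)$ if
\[
|\del_t^a\del_{x,y}^bu_s|\leq C_{ab}\,\mathsf w\,\varrho^{-b}\quad\text{uniformly in }s,\qquad\text{and}\qquad u_s\to u_0\ \text{ in }C^\infty_{loc}(z\neq0)\text{ as }s\to0.
\]

\noindent{\bf Step 1: Coordinates.} Let $\Lambda(t,z)=1+O(r^2)$ be the real-linear map that takes $e_2,e_3$, modulo $\del_t$, to $\del_x,\del_y$. For a small fixed $c>0$, replace $z$ by
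\[
z+\sum_\omega\chi\big(|z-\omega|/cs\big)\big(\Lambda(t,\omega)-1\big)(z-\omega).
\]
The added term vanishes at the roots and is supported in $r\leq2s$. Its $b$th normal derivatives are $O(s^{3-b})$, as are their $t$-derivatives. In the new coordinates, $p_1$ and $p_2$ in \eqref{localD} vanish along the new components. So $p_1,p_2=\cO(\varrho)$ and $p_0,p_3=\cO(1)$, and $P$ preserves each class $\cO(\mathsf w)$. We use these coordinates from now on.

\medskip\noindent{\bf Step 2: A uniform primitive.} Let $k\geq-1$ be an integer and let $f=\cO(|q|^{1/2}R^{k+3/4})$ be supported in the tube. With $\tilde f=q^{-1/2}f$, define
\[
u=q^{1/2}\Big(\mathcal C\big(1_{r<s}\tilde f\big)+z^{k+2}\,\mathcal C\big(1_{r\geq s}z^{-k-2}\tilde f\big)\Big).
\]
Then $\delbar u=f$. The first term in parentheses is $O(s^{k+7/4})$. In the second, $\mathcal C$ is applied to a function that is $O(r^{-5/4})$, so that term is $O(r^{k+7/4})$. The formula commutes with $\del_t$, and it converges as $s\to0$ by dominated convergence. Interior estimates on discs of radius $\varrho/2$ give $u=\cO(|q|^{1/2}R^{k+7/4})$.

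\medskip\noindent{\bf Step 3: Matching $\Phi$ to high order.} For every $k\geq-1$ we construct a family $\Theta_s^k$, on a tube independent of $s$, with
\[
\Theta_s^k=q^{1/2}v+\cO(|q|^{1/2}R^{3/4}),\qquad\D\Theta_s^k=\cO(|q|^{1/2}R^{k+3/4}),\qquad\Phi-\Theta_0^k\in\cA^{m/2+k+7/4}.
\]
Begin with $\Theta_s^{-1}=q^{1/2}v$. Given $\Theta_s^k$, Step 2 provides $u_s=\cO(|q|^{1/2}R^{k+7/4})$ with $\D_\perp u_s=-\D\Theta_s^k$ on a smaller tube. Then
\[
\D(\Theta_s^k+u_s)=Pu_s=\cO(|q|^{1/2}R^{k+7/4}).
\]
By Lemma \ref{local}(a), $\Phi-\Theta_0^k-u_0\in v'(t)z^{m/2+k+2}+\cA^{m/2+k+11/4}$ for some smooth $v'$. Set
\[
\Theta_s^{k+1}=\Theta_s^k+u_s+q^{1/2}z^{k+2}v'.
\]

Now fix a large $k$, and a cut-off $\chi_1(r)$ that equals 1 near $r=0$ and is supported where $\Theta^k_s$ is defined. Put $\Phi_0'=\Phi$, and for $s>0$ put
\[
\Phi_s'=\chi_1\Theta_s^k+\big(1-\chi(r/2s)\big)\big(\Phi-\chi_1\Theta_0^k\big).
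\]
This equals $\Phi$ outside the tube. Inside, $\Phi_s'=q^{1/2}v+\cO(|q|^{1/2}R^{3/4})$ and $\D\Phi_s'=\cO(|q|^{1/2}R^k)$.

\medskip\noindent{\bf Step 4: Absorbing the error.} Rescale each disc $|z-\omega|\leq cs$ to unit size. The operators $cs\D$ then form a bounded family in the sense of Lemma \ref{local}(b), and $s^{-k-m/2}\D\Phi_s'$ is bounded in $\cA^{1/4}$. That lemma gives a correction, supported in these discs and of size $O(s^{k+1+m/2})$ in the rescaled space $\cA^{5/4}$. After adding it, the error is $O(s^{k+m/2})$ in the rescaled space $\cA^\infty$. Call the corrected section $\Phi_s$. Since $\varrho\asymp R$ outside the discs,
\[
\Phi_s=q^{1/2}v+\cO(|q|^{1/2}R^{3/4}),\qquad\D\Phi_s=\cO(|q|^{1/2}\varrho^k),
\]
and $\D\Phi_s$ is flat along the new components.

Thus $|\Phi_s|\asymp|q|^{1/2}$ on a small tube independent of $s$. Outside that tube $\Phi_s\to\Phi$ smoothly, so no other zeros appear. The form $b_s=\mathbf b(\Phi_s,\D\Phi_s)$ is flat along the new components, hence smooth on $Y$. It satisfies $|\nabla^jb_s|\leq C_j\varrho^{k-j}$, and the coordinate change of Step 1 preserves these bounds. Away from the original component, $b_s\to\mathbf b(\Phi,0)=0$ in $C^\infty_{loc}$. It follows that $b_s\to0$ in $C^{k-1}(Y)$.

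By \eqref{absorb}, $\Phi_s$ is harmonic once $b_s$ is added to the connection. Also $|\nabla\Phi_s|\leq C\varrho^{-1/2}$. So $\nabla\Phi_s\in L^2$, and the functions $|\Phi_s|$ are bounded in $C^{0,1/2}$ and converge to $|\Phi|$ in $C^{0,1/5}$. Finally let $k\to\infty$, taking $s=s(k)$ small enough.
\end{proof}

Theorem \ref{density} follows from Proposition \ref{constantorder} by applying Proposition \ref{split} to each component with $d_i\geq2$.

\begin{proof}[Proof of Theorem \ref{mainb}]
Let $\Phi^{(n)}$ be non-degenerate spinors approximating $\Phi_0$, as in Theorem \ref{density}. Orient the copies of $\cZ_i$ parallel to $\cZ_i$, and let $L^{(n)}$ be the line bundle that Theorem \ref{maina} associates with $\Phi^{(n)}$.

Outside a shrinking tube about $\cZ_0$, both $L^{(n)}$ and $L_{\mathbf d}$ equal $\ell\otimes\C$. The obstruction to extending this identification over the tube about $\cZ_i$ is an integer, the relative Chern number on a meridian disc. It vanishes, because the squares of both bundles have Chern number $-d_i$ there relative to the unit section of $\ell^2$. So we may take $L^{(n)}=L_{\mathbf d}$.

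Apply Theorem \ref{maina} to each $\Phi^{(n)}$, with a parameter $\e_n$. If $\e_n\to0$ sufficiently fast, the resulting monopoles and auxiliary connections have all the required properties.
\end{proof}

{\small
\begin{thebibliography}{MSWW}

\bibitem[BW]{BW} G. Bera and T. Walpuski, \emph{Dirac operators twisted by ramified Euclidean line bundles}, arXiv:2503.01392.

\bibitem[DW1]{DW1} A. Doan and T. Walpuski, \emph{Deformation theory of the blown-up Seiberg-Witten equation in dimension three}, Selecta Math. (N.S.) 26 (2020).

\bibitem[DW2]{DW2} A. Doan and T. Walpuski, \emph{On the existence of harmonic $\Z_2$ spinors}, J. Differential Geom. 117 (2021).

\bibitem[Hay]{Hay} A. Haydys, \emph{The infinitesimal multiplicities and orientations of the blow-up set of the Seiberg-Witten equation with multiple spinors}, Adv. Math. 343 (2019).

\bibitem[HW]{HW} A. Haydys and T. Walpuski, \emph{A compactness theorem for the Seiberg-Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. 25 (2015).

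\bibitem[HPW]{HPW} S. He, G. J. Parker and T. Walpuski, \emph{The universal moduli space of non-degenerate $\Z/2\Z$ harmonic spinors}, arXiv:2609.02848.

\bibitem[HS]{HS} S. He and W. A. Salm, \emph{Metric perturbations and deformations of $\vec k$-nondegenerate $\Z/2$-harmonic 1-forms}, arXiv:2603.14949.

\bibitem[LPZ]{LPZ} Y. Li, D. Parise and Y. Zhang, \emph{On the regularity of branching loci for $\Z_2$-harmonic spinors}, arXiv:2611.21174.

\bibitem[Maz]{Maz} R. Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations 16 (1991).

\bibitem[MSWW]{MSWW} R. Mazzeo, J. Swoboda, H. Weiss and F. Witt, \emph{Ends of the moduli space of Higgs bundles}, Duke Math. J. 165 (2016).

\bibitem[P1]{P1} G. J. Parker, \emph{Concentrating local solutions of the two-spinor Seiberg-Witten equations on 3-manifolds}, arXiv:2210.08148.

\bibitem[P2]{P2} G. J. Parker, \emph{Deformations of $\Z_2$-harmonic spinors on 3-manifolds}, arXiv:2301.06245.

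\bibitem[P3]{P3} G. J. Parker, \emph{Gluing $\Z_2$-harmonic spinors and Seiberg-Witten monopoles on 3-manifolds}, arXiv:2402.03682.

\bibitem[P4]{P4} G. J. Parker, \emph{Concentrating Dirac operators and generalized Seiberg-Witten equations}, arXiv:2307.00694.

\bibitem[T1]{T1} C. H. Taubes, \emph{$\mathrm{PSL}(2;\C)$ connections on 3-manifolds with $L^2$ bounds on curvature}, Camb. J. Math. 1 (2013).

\bibitem[T2]{T2} C. H. Taubes, \emph{The zero loci of $\Z/2$ harmonic spinors in dimension 2, 3 and 4}, arXiv:1407.6206.

\bibitem[TW]{TW} C. H. Taubes and Y. Wu, \emph{Examples of singularity models for $\Z/2$ harmonic 1-forms and spinors in dimension three}, arXiv:2001.00227.

\end{thebibliography}}

\end{document}
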